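\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\title[Exact rates for norms and worst-case costs]{Exact minimax rates for norms and worst-case costs of H\"older functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A function $f$ on $[0,1]^d$ with H\"older smoothness $\beta$ is observed in white noise of level $n^{-1/2}$. We prove that, for every $r\ge1$ that is not an even integer, the minimax error for estimating $\|f\|_r$ has exact order
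\[
n^{-\beta/(2\beta+d)}(\log n)^{-(\beta+d)/(2\beta+d)}.
\]
This closes the logarithmic gap left by Lepski, Nemirovski and Spokoiny in 1999, and shows that their upper bound is not optimal. The same rate governs distributionally robust optimization against covariate shift. For every nontrivial law-invariant uncertainty set with bounded likelihood ratios, it is the minimax rate for the worst-case expected cost and for the regret of a robust decision, with no assumption on the covariate distribution. The estimator is a product of polynomials, one for each spatial scale, whose degrees decrease geometrically.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be an unknown function on $[0,1]^d$, and let $X$ be a random point with distribution $P$. We want to estimate a feature of the distribution of $f(X)$, such as an absolute moment or a tail average. Fix $\beta>0$ and $M\ge1$. The H\"older ball $\cH=\cH(\beta,M)$ consists of the functions whose partial derivatives of order less than $\beta$ (including $f$ itself) are bounded by $M$, and whose derivatives of order $\lceil\beta\rceil-1$ are H\"older continuous with exponent $\beta-\lceil\beta\rceil+1$ and constant $M$. We assume $f\in\cH$ and use two observation models.
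\begin{itemize}
\item[(W)] We observe $dY=f\,dx+n^{-1/2}dW$, where $W$ is Gaussian white noise. Here $P$ is Lebesgue measure.
\item[(R)] We observe $n$ independent copies of $(X,Y)$, where $Y\in[0,1]$ and $\E[Y\mid X]=f(X)$. The distribution $P$ of $X$ is arbitrary and unknown.
\end{itemize}
Throughout,
\begin{equation}
b:=\frac{\beta}{2\beta+d},\qquad \delta_n:=\Big(\frac{\log n}{n}\Big)^{b},\qquad \eps_n:=\frac{\delta_n}{\log n}.
\end{equation}
In model (W), $\delta_n$ is the classical rate for estimating $f$ itself in the uniform norm.

\subsubsection*{Estimation of norms}
Lepski, Nemirovski and Spokoiny \cite{LNS} studied the estimation of $\|f\|_r$ in model (W) with $d=1$. They found the minimax rate for even integers $r$. For $r=1$ they proved the upper bound $(n\log n)^{-b}$, and for every non-even $r$ they proved a lower bound that is smaller by a power of $\log n$. Han, Jiao and Mukherjee \cite{HJM} later showed that $(n\log n)^{-b}$ is exact for non-even $r$ on the larger Nikolskii--Besov balls with finite integrability index. Their lower bound does not apply to H\"older balls. To our knowledge, the original problem has remained open.

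\subsubsection*{Worst-case expected cost}
In model (R), suppose that $Y$ is the cost of a decision and that the distribution of $X$ may change while the conditional cost $f$ stays the same. Given an uncertainty set $\mathcal Q(P)$ of covariate distributions, the worst-case expected cost is
\begin{equation}\label{eq:V}
V:=\sup_{\mathbb Q\in\mathcal Q(P)}\E_{\mathbb Q}[f(X)].
\end{equation}
For $\mathcal Q(P)=\{\mathbb Q: d\mathbb Q/dP\le1/\alpha\}$, this is the average cost of the worst subpopulation of size $\alpha$ \cite{DHN}. The nominal mean can be estimated at rate $n^{-1/2}$. The excess of $V$ over the mean measures the spread of $f(X)$, and is harder to estimate.

\subsection*{Summary of contributions}
We show that $\eps_n$ is the minimax rate in both problems, for all $\beta>0$ and $d\ge1$. Table~\ref{tab} lists the results. The new rate is smaller than $(n\log n)^{-b}$ by the factor $(\log n)^{d/(2\beta+d)}$, so H\"older balls and Besov balls have different minimax rates.

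\begin{table}[h]
\caption{Exact minimax rates}\label{tab}
\begin{tabular}{|l|l|l|}
\hline
Problem & Rate & Reference\\
\hline
$\|f\|_r$, non-even $r$, Besov ball, $d=1$ & $(n\log n)^{-b}$ & \cite{HJM}\\
$\|f\|_r$, non-even $r$, H\"older ball & $\eps_n$ & Theorem \ref{thm:norm}\\
Worst-case expected cost, unknown $P$ & $\eps_n$ & Theorem \ref{thm:dro}(a)\\
Regret of a robust decision, unknown $P$ & $\eps_n$ & Theorem \ref{thm:dro}(b), (c)\\
\hline
\end{tabular}
\end{table}

The main step is the upper bound. The estimators of \cite{LNS,HJM} smooth $f$ at one bandwidth and count all finer variation as bias. On a H\"older ball, however, the contribution of each finer scale has a known uniform bound, and these bounds decrease geometrically. A polynomial of low degree therefore suffices to capture the effect of a fine scale. We use degree of order $\log n$ at the coarsest scale and geometrically smaller degrees after that. The stochastic error then stays within a small power of $n$ of the parametric rate, although the finest scales are too noisy to be recovered.

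\subsection*{Overview of paper}
Section \ref{sec:lit} discusses earlier work. Section \ref{sec:gen} gives two general tools, a multiscale estimator and a lower bound for homogeneous functionals. Section \ref{sec:rates} derives the minimax rates, and Section \ref{sec:ex} contains examples. All proofs are in the Appendix.

\begin{remark}
The estimators use $\beta$ and $M$, and may use auxiliary randomization. Constants $c,C>0$ may change from line to line. They depend on the fixed parameters of a statement, but never on $n$, $f$ or $P$. All statements concern sufficiently large $n$.
\end{remark}

\section{Literature Review}\label{sec:lit}

The standard approach to a nonsmooth functional is to approximate it by a polynomial, estimate the polynomial without bias, and prove a lower bound with two priors whose moments agree. It goes back to \cite{LNS}, where trigonometric polynomials are used. Cai and Low \cite{CL} obtained sharp results for the $\ell_1$ norm of a normal mean vector. We follow this approach. For $r=1$, our lower bound is what one gets by placing the priors of \cite{CL} on disjoint bumps. The version proved here covers a general class of functionals and both observation models.

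The difference between H\"older and Besov-type constraints also appears in entropy estimation. Exact rates are known on Lipschitz balls with a finite integrability index \cite{HJWW}, while the lower bound for H\"older balls in \cite{JGH} is smaller by a power of $\log n$. The priors of \cite{HJM,HJWW} contain rare tall bumps, which a H\"older constraint excludes. Theorem \ref{thm:norm} shows that, for norms, excluding them changes the rate.

Several ingredients of our estimator have precedents. For polynomial and other smooth functionals, Kerkyacharian and Picard \cite{KP} and Robins, Li, Tchetgen and van der Vaart \cite{RLTV} control variance by discarding products that contain too many high-resolution factors. Koltchinskii and Li \cite{KL} estimate Taylor expansions by products of estimators from independent subsamples. Our construction assigns a separate degree to each scale and lets the total degree grow like $\log n$.

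Duchi, Hashimoto and Namkoong \cite{DHN} formulated the minimization of the worst-subpopulation cost. They gave nonparametric upper and lower bounds that deteriorate with $d$ but do not determine the rate. Li, Namkoong and Xia \cite{LNX} bound the evaluation error in terms of the error of a fitted conditional cost. The excess of a worst-case expectation over the nominal mean is a generalized measure of deviation; see Rockafellar, Uryasev and Zabarankin \cite{RUZ} and Gotoh, Kim and Lim \cite{GKL}. We use this property to obtain one lower bound for all the uncertainty sets considered here.

\section{Multiscale estimation and deviation}\label{sec:gen}

\subsection*{One polynomial for each scale}
Fix $\gamma\in(0,1]$, $K\ge0$ and $q\ge2$. For an integer $L\ge2$ and a number $A>0$, put
\begin{equation}\label{eq:par}
J:=\lceil\gamma^{-1}\log_2L\rceil,\qquad m_j:=\lceil 6L\,2^{-\gamma j/2}\rceil,\qquad R:=\frac{A}{1-2^{-\gamma}} .
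\end{equation}
Since $L\le2^{\gamma J}\le2L$, we have
\begin{equation}\label{eq:m}
4\sqrt L\le m_j\le 7L\,2^{-\gamma j/2}\qquad(0\le j\le J).
\end{equation}
Let $Z_{jk}$, for $0\le j\le J$ and $1\le k\le m_j$, be independent real random variables with
\begin{equation}\label{eq:hyp}
\E Z_{jk}=\Delta_j,\qquad |\Delta_j|\le A2^{-\gamma j},\qquad \|Z_{jk}-\Delta_j\|_q\le s_j\le A2^{Kj}.
\end{equation}
Thus the signal decreases with $j$ while the noise may grow. The sum $\sum_j\Delta_j$ lies in $[-R,R]$.

Let $\Psi(t)=\sum_{|l|\le L}c_le^{i\xi_lt}$, with $\xi_l=\pi l/(2R)$, be a real trigonometric polynomial, and write $\osc\Psi=\max\Psi-\min\Psi$. We estimate $\Psi(\sum_j\Delta_j)$ by
\begin{equation}\label{eq:T}
T:=\operatorname{Re}\sum_{|l|\le L}c_l\prod_{j=0}^JE_j(\xi_l),
\qquad
E_j(\xi):=\sum_{k=0}^{m_j}\frac{(i\xi)^k}{k!}\,Z_{j1}\cdots Z_{jk}.
\end{equation}

\begin{lemma}\label{lem:key}
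Under \eqref{eq:hyp}, there are constants $C$ and $C_0\ge1$, depending only on $\gamma$ and $K$, such that
\begin{align}
\Big|\E T-\Psi\Big(\sum_{j=0}^J\Delta_j\Big)\Big|&\le Ce^{-\sqrt L}\osc\Psi,\label{eq:bias}\\
\|T-\E T\|_q&\le e^{C_0L}\,\frac{\osc\Psi}{A}\,\max_js_j.\label{eq:fluc}
\end{align}
\end{lemma}

The exponent in \eqref{eq:fluc} is linear in $L$ for every fixed $K$. We can therefore take $L$ to be a small multiple of $\log n$. A Lipschitz function on $[-R,R]$ can be approximated by such a $\Psi$ to within $CA/L$. In our applications $A$ is of order $\delta_n$, which gives the rate $\eps_n$.

\subsection*{Deviation is hard to estimate}
The matching lower bound needs only the following properties of the functional.

\begin{assumption}\label{ass}
For some $p\in[1,\infty)$, the number $\cT(U)$ is defined for every real random variable $U$ with a finite $p$th moment, depends only on the law of $U$, and satisfies:
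\begin{enumerate}
\item $\cT(tU)=t\,\cT(U)$ for $t\ge0$;
\item $|\cT(U)-\cT(U')|\le C\|U-U'\|_p$ for every coupling of $U$ and $U'$;
\item there are bounded $U_0,U_1$ with equal moments of orders $1,\dots,\lfloor p\rfloor$ and $\cT(U_0)<\cT(U_1)$.
\end{enumerate}
\end{assumption}

A measure of deviation is positively homogeneous and vanishes only on constants. It therefore satisfies (1), and it satisfies (3) with $p=1$. The same holds for the mean plus a measure of deviation.

\begin{proposition}\label{prop:lower}
Let Assumption \ref{ass} hold and let $X$ be uniform on $[0,1]^d$. There are $c>0$, numbers $\tau_n\to0$, and priors $\Pi_0,\Pi_1$ (depending on $n$) on $\{f\in\cH(\beta,M/2):\|f\|_\infty\le1/2\}$ with the following properties.
\begin{enumerate}
\item[(i)] $\Pi_0\{\cT(f(X))\le\tau_n-c\eps_n\}\to1$ and $\Pi_1\{\cT(f(X))\ge\tau_n+c\eps_n\}\to1$.
\item[(ii)] The total variation distance between the laws of the data under $\Pi_0$ and $\Pi_1$ tends to zero. This holds in model (W), and also in model (R) with $Y\mid X\sim\mathrm{Bernoulli}(\frac12+f(X))$.
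\end{enumerate}
In either model, every estimator of $\cT(f(X))$ has worst-case expected absolute error at least $c\eps_n/3$.
\end{proposition}

\section{Minimax rates: Explicit formulas}\label{sec:rates}

\subsection{$L_r$ norms}

\begin{theorem}\label{thm:norm}
Let $\beta>0$ and $d\ge1$, and let $r\in[1,\infty)$ not be an even integer. In model (W),
\[
c\,\eps_n\;\le\;\inf_{\widehat N}\sup_{f\in\cH}\E\big|\widehat N-\|f\|_r\big|\;\le\;C\eps_n .
\]
\end{theorem}

\subsection{Lipschitz functionals with unknown design}
In model (R), the distribution $P$ may have atoms, gaps or a singular part, and $f$ need not be estimable in the uniform norm. We let the amplitude $A$ in Lemma \ref{lem:key} depend on the location and show that its average under $P$ is still of order $\delta_n$. The result holds for polynomially many functionals at once.

\begin{proposition}\label{prop:upper}
Fix $\vartheta\ge0$. In model (R), suppose that each observation carries at most $n^\vartheta$ responses $Y^{(i)}\in[0,1]$, with regression functions $f_i\in\cH$. Let $\Phi_i:\mathbb R\to\mathbb R$ be known $1$-Lipschitz functions. There are estimators $\widehat I_i$ such that, for every $P$,
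\[
\E\max_i\Big|\widehat I_i-\int\Phi_i(f_i)\,dP\Big|\le C\eps_n .
\]
\end{proposition}

\subsection{Worst-case expected cost and robust decisions}
Fix $\Lambda<\infty$. Let $\cZ$ be a set of nondecreasing functions $\zeta:(0,1)\to[0,\Lambda]$ with integral one, at least one of which is nonconstant. Let $\mathcal Q(P)$ consist of the distributions with $P$-density $x\mapsto\E[\zeta(S)\mid X=x]$, where $\zeta\in\cZ$ and $S$ is a uniform variable coupled with $X$ in any way. By the rearrangement inequality, \eqref{eq:V} becomes
\begin{equation}\label{eq:rho}
V=\rho(f(X)),\qquad \rho(U):=\sup_{\zeta\in\cZ}\int_0^1F_U^{-1}(s)\zeta(s)\,ds .
\end{equation}
Up to the exclusion of the mean, this is the general form of a law-invariant coherent risk measure with likelihood ratios bounded by $\Lambda$ \cite{Kus}.

For the decision problem, let $\Theta\subset[0,1]^{d_\Theta}$ be nonempty. We observe $n$ independent copies of $(X,Y)$, where $Y$ may now take values in any space. The known cost $\ell(\theta,X,Y)\in[0,1]$ is Lipschitz in $\theta$ with a fixed constant, and each conditional cost $f_\theta(x)=\E[\ell(\theta,X,Y)\mid X=x]$ belongs to $\cH$. Put $V(\theta):=\rho(f_\theta(X))$.

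\begin{theorem}\label{thm:dro}
Let $\beta>0$ and $d\ge1$, and let $\rho$ be as in \eqref{eq:rho}.
\begin{enumerate}
\item[(a)] In model (R), the minimax expected absolute error for estimating $V$ lies between $c\eps_n$ and $C\eps_n$.
\item[(b)] There are an estimator $\widehat V(\cdot)$ and a decision $\widehat\theta$ such that, for every $P$,
\[
\E\sup_{\theta\in\Theta}|\widehat V(\theta)-V(\theta)|\le C\eps_n,
\qquad
\E V(\widehat\theta)-\inf_{\theta\in\Theta}V(\theta)\le C\eps_n .
\]
\item[(c)] For $\Theta=[0,1]$, $Y=(Y^0,Y^1)\in[0,1]^2$ and $\ell=(1-\theta)Y^0+\theta Y^1$, every decision rule has worst-case expected regret at least $c\eps_n$.
\end{enumerate}
The lower bounds hold even when $P$ is known to be uniform.
\end{theorem}

\section{Examples}\label{sec:ex}

\subsection{The $L_1$ norm of a Lipschitz function}
For $\beta=d=1$, the plug-in rate is $n^{-1/3}$ and the upper bound of \cite{LNS} is $n^{-1/3}(\log n)^{-1/3}$. By Theorem \ref{thm:norm}, the minimax rate is $n^{-1/3}(\log n)^{-2/3}$.

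\subsection{Worst subpopulations}
Fix $\alpha\in(0,1)$ and let $\cZ$ contain only $\zeta=\alpha^{-1}\mathbf 1_{[1-\alpha,1)}$. Then $V(\theta)$ is the worst-subpopulation cost of \cite{DHN}. For Lipschitz conditional costs, the minimax regret has order
\[
n^{-1/(d+2)}(\log n)^{-(d+1)/(d+2)} .
\]
This holds for every fixed $\alpha<1$, whereas the nominal problem $\alpha=1$ has rate $n^{-1/2}$.

\subsection{Measures of spread}
The sample mean estimates $\E f(X)$ with error $O(n^{-1/2})=o(\eps_n)$. Hence the deviation $\rho(f(X))-\E f(X)$ also has minimax rate $\eps_n$. The preceding choice of $\zeta$ gives the CVaR deviation. The choice $\zeta(s)=2s$ gives half of Gini's mean difference $\E|f(X)-f(X')|$, where $X'$ is an independent copy of $X$.

\section{Conclusion}

On a H\"older ball, non-even $L_r$ norms can be estimated with an error equal to the uniform estimation error divided by $\log n$, and no better. The same is true of worst-case expected costs with bounded likelihood ratios, whatever the covariate distribution. We have not determined the leading constants, their dependence on $\Lambda$, or the rates for uncertainty sets with unbounded likelihood ratios.

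\begin{thebibliography}{99}

\bibitem{CL} T. T. Cai and M. G. Low. Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. \emph{Ann. Statist.} 39 (2011), 1012--1041.

\bibitem{DL} R. A. DeVore and G. G. Lorentz. \emph{Constructive Approximation}. Springer, 1993.

\bibitem{DHN} J. Duchi, T. Hashimoto and H. Namkoong. Distributionally robust losses for latent covariate mixtures. \emph{Oper. Res.} 71 (2023), 649--664.

\bibitem{GKL} J. Gotoh, M. J. Kim and A. E. B. Lim. Worst-case sensitivity. arXiv:2010.10794, 2020.

\bibitem{HJM} Y. Han, J. Jiao and R. Mukherjee. On estimation of $L_r$-norms in Gaussian white noise models. \emph{Probab. Theory Related Fields} 177 (2020), 1243--1294.

\bibitem{HJWW} Y. Han, J. Jiao, T. Weissman and Y. Wu. Optimal rates of entropy estimation over Lipschitz balls. \emph{Ann. Statist.} 48 (2020), 3228--3250.

\bibitem{JGH} J. Jiao, W. Gao and Y. Han. The nearest neighbor information estimator is adaptively near minimax rate-optimal. \emph{NeurIPS}, 2018.

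\bibitem{KP} G. Kerkyacharian and D. Picard. Estimating nonquadratic functionals of a density using Haar wavelets. \emph{Ann. Statist.} 24 (1996), 485--507.

\bibitem{KL} V. Koltchinskii and M. Li. Functional estimation in high-dimensional and infinite-dimensional models. Preprint, 2023.

\bibitem{Kus} S. Kusuoka. On law invariant coherent risk measures. \emph{Adv. Math. Econ.} 3 (2001), 83--95.

\bibitem{LNS} O. Lepski, A. Nemirovski and V. Spokoiny. On estimation of the $L_r$ norm of a regression function. \emph{Probab. Theory Related Fields} 113 (1999), 221--253.

\bibitem{LNX} M. Li, H. Namkoong and S. Xia. Evaluating model performance under worst-case subpopulations. \emph{NeurIPS}, 2021.

\bibitem{RLTV} J. Robins, L. Li, E. Tchetgen and A. van der Vaart. Higher order influence functions and minimax estimation of nonlinear functionals. In \emph{Probability and Statistics: Essays in Honor of David A. Freedman}, IMS, 2008, 335--421.

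\bibitem{RUZ} R. T. Rockafellar, S. Uryasev and M. Zabarankin. Generalized deviations in risk analysis. \emph{Finance Stoch.} 10 (2006), 51--74.

\end{thebibliography}

\appendix

\section{Proofs from Section \ref{sec:gen}}

\subsection{Proof of Lemma \ref{lem:key}}
Since $R\ge2A$, every frequency $\xi=\xi_l$ satisfies $|\xi|\le L/A$. The term $l=0$ in \eqref{eq:T} equals $c_0$, and $|c_l|\le\osc\Psi$ for $l\ne0$.

\subsubsection*{Bias}
By independence, $\E E_j(\xi)$ is the Taylor polynomial of degree $m_j$ of $e^{i\xi\Delta_j}$. We have $|\xi\Delta_j|\le L2^{-\gamma j}\le m_j/6$. Hence, by \eqref{eq:m},
\[
|\E E_j(\xi)-e^{i\xi\Delta_j}|\le\frac{|\xi\Delta_j|^{m_j+1}}{(m_j+1)!}\le\Big(\frac e6\Big)^{m_j+1}\le e^{-2\sqrt L}.
\]
The $E_j(\xi)$ are independent and $|e^{i\xi\Delta_j}|=1$, so
\[
\Big|\E\prod_jE_j(\xi)-e^{i\xi\sum_j\Delta_j}\Big|\le\big(1+e^{-2\sqrt L}\big)^{J+1}-1\le C(J+1)e^{-2\sqrt L}.
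\]
Summing over the $2L$ nonzero frequencies gives \eqref{eq:bias}.

\subsubsection*{Fluctuation}
We have $\|Z_{jk}\|_q\le2A2^{Kj}$. Put
\[
M_j:=\sum_{k=0}^{m_j}\frac{(2L2^{Kj})^k}{k!}.
\]
The $L^q$ norm of a product of independent variables is the product of their norms, so $\|E_j(\xi)\|_q\le M_j$. Replacing one factor at a time by its mean gives
\[
\|Z_{j1}\cdots Z_{jk}-\Delta_j^k\|_q\le ks_j(2A2^{Kj})^{k-1}.
\]
It follows that $\|E_j(\xi)-\E E_j(\xi)\|_q\le(L/A)s_jM_j$. The same replacement over $j$ gives
\begin{equation}\label{eq:tel}
\Big\|\prod_jE_j(\xi)-\prod_j\E E_j(\xi)\Big\|_q\le\frac LA\Big(\sum_js_j\Big)\prod_jM_j .
\end{equation}
Since $2L2^{Kj}\le2^{(K+1)j}m_j$, we have $M_j\le2^{(K+1)jm_j}e^{m_j}$. By \eqref{eq:m},
\[
\sum_{j=0}^J\log M_j\le7L\sum_{j\ge0}2^{-\gamma j/2}\big(1+(K+1)j\big)\le CL .
\]
Multiply \eqref{eq:tel} by $|c_l|$ and sum over $l\neq0$. The factor $2L^2(J+1)e^{CL}$ is at most $e^{C_0L}$, which proves \eqref{eq:fluc}. \qed

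\subsection{Proof of Proposition \ref{prop:lower}}
Write $\widehat\sigma(\xi)=\int e^{i\xi u}\sigma(du)$, and let $W_p$ be the Wasserstein distance. Convergence in $W_p$ is equivalent to weak convergence together with convergence of $p$th absolute moments. By Assumption \ref{ass}(2), $\cT$ is Lipschitz for $W_p$.

\subsubsection*{Two laws with the same low frequencies}
Let $m=\lfloor p\rfloor$, and let $\sigma_0$ be the law of $U_0$ minus the law of $U_1$. Choose a real Schwartz function $k$ with $\widehat k=1$ on $[-2,2]$. For $0<t<1$ put
\[
\chi_t(x):=\int t\,k(t(x-u))\,\sigma_0(du).
\]
The measure $\sigma_0$ has compact support and annihilates polynomials of degree at most $m$. Taylor's formula therefore gives
\[
|\chi_t(x)|\le Ct^{m+2}\sup_{|y-tx|\le C}|k^{(m+1)}(y)|,
\qquad
\int(1+|x|^p)|\chi_t(x)|\,dx\le Ct^{m+1-p}.
\]
The last bound tends to zero with $t$. Also $\int\chi_t=0$, so the positive and negative parts $\chi_t^\pm$ have the same mass $w_t$. Define
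\[
\mu_0:=\frac{\operatorname{law}(U_0)+\chi_t^-\,dx}{1+w_t},\qquad
\mu_1:=\frac{\operatorname{law}(U_1)+\chi_t^+\,dx}{1+w_t}.
\]
These laws have moments of all orders and converge in $W_p$ to the laws of $U_0,U_1$. Fix $t$ so small that $\cT(\mu_0)<\cT(\mu_1)$. The Fourier transform of $\mu_0-\mu_1$ is $\widehat\sigma_0(\xi)(1-\widehat k(\xi/t))/(1+w_t)$, which vanishes for $|\xi|\le2t$. After multiplying both random variables by $t$, we may assume that
\[
\Gamma:=\cT(\mu_1)-\cT(\mu_0)>0,\qquad \widehat\sigma=0\text{ on }[-2,2],\quad\text{where }\sigma:=\mu_0-\mu_1 .
\]
These laws do not depend on $n$.

\subsubsection*{Truncation}
In this proof, let $L:=8\log n$. Let $\nu_i$ be the measure $e^{-u^2/L}\mathbf 1_{\{|u|\le L\}}\mu_i(du)$, with the missing mass placed at zero. Let $G$ be standard normal. For $v\in\{1,2\}$, the Fourier transform of $e^{-vu^2/(2L)}\sigma(du)$ at $\xi$ is
\[
\E\,\widehat\sigma\big(\xi+\sqrt{v/L}\,G\big).
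\]
If $v=1$ and $|\xi|\le1$, or if $v=2$ and $\xi=0$, its modulus is at most $2\Pr(|G|>\sqrt L)\le4e^{-L/2}$. Restricting either measure to $|u|\le L$ changes its transform by at most $2e^{-L/2}$. The case $v=2$ shows that the two added atoms differ by at most $6e^{-L/2}$.

Consequently, the measure $\varsigma(du):=e^{u^2/(2L)}(\nu_0-\nu_1)(du)$ satisfies $|\widehat\varsigma|\le12e^{-L/2}$ on $[-1,1]$ and $|\widehat\varsigma|\le3$ everywhere. Hence
\begin{equation}\label{eq:chi}
\begin{split}
\iint e^{uv/L}(\nu_0-\nu_1)(du)(\nu_0-\nu_1)(dv)
&=\iint e^{-(u-v)^2/(2L)}\varsigma(du)\varsigma(dv)\\
&=\E\big|\widehat\varsigma(G/\sqrt L)\big|^2\le Ce^{-L/2}=Cn^{-4}.
\end{split}
\end{equation}

\subsubsection*{The priors}
Fix a smooth function $\varphi$ with compact support in $(0,1)^d$, such that $0\le\varphi\le1$ and $\varphi=1$ outside a subset of the cube of measure $\eta$. The constant $\eta$ is chosen below. Divide $[0,1]^d$ into cubes $Q$ of side $h$ with corners $x_Q$. Under $\Pi_i$, let
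\[
f(x)=\eps'\sum_Qu_Q\,\varphi\Big(\frac{x-x_Q}{h}\Big),
\]
where the $u_Q$ are independent with law $\nu_i$. Here $\eps':=(LI)^{-1/2}$, with $I:=nh^d\|\varphi\|_2^2$ in model (W) and $I:=8nh^d\|\varphi\|_2^2$ in model (R). To use the same priors in both models, take the second value of $I$; an observation in (W) can be generated from one with $8n$ in place of $n$ by adding noise.

Take $1/h=\lfloor c_1(n/\log n)^{1/(2\beta+d)}\rfloor$. The bump heights are at most $\eps'L=(L/I)^{1/2}$. If $c_1$ is small, this is a sufficiently small multiple of $h^\beta$. Then $f\in\cH(\beta,M/2)$ and $\|f\|_\infty\le1/2$. Moreover $\eps'\asymp\eps_n$.

\subsubsection*{Proof of (i)}
The laws $\nu_i$ converge to $\mu_i$ in total variation. Their absolute moments of every order converge by dominated convergence. By Chebyshev's inequality, the empirical law of the $u_Q$ therefore converges to $\mu_i$ in $W_p$, in probability.

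The $W_p$ distance between this empirical law and the law of $f(X)/\eps'$ is at most $\eta^{1/p}(h^d\sum_Q|u_Q|^p)^{1/p}$. Thus, for a small fixed $\eta$, we have $|\cT(f(X))-\eps'\cT(\mu_i)|\le\eps'\Gamma/4$ with probability tending to one. This proves (i) with $\tau_n:=\eps'(\cT(\mu_0)+\cT(\mu_1))/2$.

\subsubsection*{Proof of (ii)}
In model (W), use noise level $(8n)^{-1/2}$. In model (R), use a Poisson sample of mean size $2n$. It contains at least $n$ observations except on an event of probability $e^{-cn}$, so this change costs $o(1)$ in total variation. The data in different cubes are now independent in both models.

In one cube, let $\mathcal L_u$ be the likelihood ratio of $u_Q=u$ to $u_Q=0$. In both models,
\[
\E_0[\mathcal L_u\mathcal L_v]=\exp(I\eps'^2uv)=e^{uv/L}.
\]
For white noise this is the Cameron--Martin formula. For the Poisson sample it follows from the identity
\[
\E_0[\mathcal L_u\mathcal L_v]=\exp\int\frac{(\lambda_u-\lambda_0)(\lambda_v-\lambda_0)}{\lambda_0},
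\]
where the intensities on $Q\times\{0,1\}$ are $n(1\pm2f)$.

By \eqref{eq:chi} and the Cauchy--Schwarz inequality, the two mixtures in one cube have total variation distance at most $Cn^{-2}$. There are at most $n$ cubes, which proves (ii).

Finally, compare any estimator with $\tau_n$. By (ii), the two error probabilities of this test sum to at least $1-o(1)$. By (i), under one of the priors the estimator then errs by at least $c\eps_n$ with probability at least $1/2-o(1)$. \qed

\section{Proofs from Section \ref{sec:rates}}

\subsubsection*{Preliminaries}
Put $\gamma:=\min(\beta,1)$, $1/h:=\lceil(n/\log n)^{1/(2\beta+d)}\rceil$ and $\delta:=h^\beta$. Then
\begin{equation}\label{eq:bal}
\delta\asymp\delta_n,\qquad \frac{\log n}{nh^d}\asymp\delta^2 .
\end{equation}
Partition $[0,1]^d$ into cubes $Q$ of side $h$. For $x\in Q$ let $z=z(x):=(x-x_Q)/h$. Let $v(x)\in\mathbb R^D$ be the vector of monomials in $z$ of degree less than $\beta$, so that $|v|^2\le D$. Taylor's formula gives $f=\lambda_Q^\top v+e$ on $Q$, where
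\begin{equation}\label{eq:taylor}
|\lambda_Q|\le C,\qquad |e|\le C\delta,\qquad |e(x)-e(x')|\le C\delta|z-z'|^\gamma .
\end{equation}

We use Jackson's theorem \cite[Chapter 7]{DL} in the following form. Let $s>0$. Suppose a function of period $4R$ has a derivative of order $\lceil s\rceil-1$ that is H\"older with exponent $s-\lceil s\rceil+1$ and constant $H$. Then it is uniformly within $C_sH(R/L)^s$ of a trigonometric polynomial of degree at most $L$. The polynomial is obtained by a linear operator, so it depends measurably on any parameters.

An $H$-Lipschitz function on $[-R,R]$ extends by reflection to an $H$-Lipschitz function of period $4R$. It therefore has an approximant $\Psi$ with
\begin{equation}\label{eq:jack}
\text{error on $[-R,R]$ at most }CHR/L,\qquad \osc\Psi\le CHR .
\end{equation}

\subsection{Proof of Theorem \ref{thm:norm}}

\subsubsection*{Lower bound}
The functional $\cT(U)=\|U\|_r$ satisfies Assumption \ref{ass}(1) and (2) with $p=r$. Since $|t|^r$ is not a polynomial on $[-1,1]$, one of its divided differences of order $\lfloor r\rfloor+1$ is nonzero. This divided difference is a finitely supported signed measure that annihilates polynomials of degree at most $\lfloor r\rfloor$. Its normalized positive and negative parts give (3). Now apply Proposition \ref{prop:lower}.

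\subsubsection*{Splitting the data}
Let $L:=\lfloor\kappa\log n\rfloor$ for a small $\kappa\in(0,1)$ chosen below, and put $\eps:=\delta/L\asymp\eps_n$. Define $J$ and $m_j$ by \eqref{eq:par}.

Using auxiliary Gaussian noise, we can split the observation into independent observations of $f$ with noise levels $n_i^{-1/2}$, provided $\sum_i n_i\le n$. Take one with precision $n/2$. For each $j\le J$, take $m_j$ more, denoted $Y_{jk}$, with precision $n_j:=n2^{-j}/(28L)$. This is possible because $m_j\le7L$.

Let $\tilde f$ be the projection of the first observation onto polynomials of degree less than $\beta$ on each cube. Its coefficient vector on $Q$ differs from $\lambda_Q$ by a bias of size $O(\delta)$ and a Gaussian vector with covariance $O(1/(nh^d))$. By \eqref{eq:bal} and a union bound, all these differences are at most $C\delta$ with probability at least $1-1/n$. We condition on a first observation with this property. The residual $g:=f-\tilde f$ then satisfies, on each cube,
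\begin{equation}\label{eq:gW}
|g|\le C\delta,\qquad |g(x)-g(x')|\le C\delta|z-z'|^\gamma .
\end{equation}

\subsubsection*{The scales}
Let $B_j(x)$ be the dyadic subcube of $Q$ of side $h2^{-j}$ that contains $x$. Let $u_j(x)$ be the average of $g$ over $B_j(x)$. Put $u_{-1}:=0$ and $\Delta_j:=u_j-u_{j-1}$.

Define $Z_{jk}(x)$ as the average of $dY_{jk}-\tilde f\,dx$ over $B_j(x)$ minus its average over $B_{j-1}(x)$, omitting the second term when $j=0$. Then $\E Z_{jk}=\Delta_j$. By \eqref{eq:gW} and \eqref{eq:bal},
\[
|\Delta_j|\le C\delta2^{-\gamma j},\qquad
\|Z_{jk}-\Delta_j\|_2\le 2(n_jh^d2^{-jd})^{-1/2}\le C\delta\,2^{j(d+1)/2}.
\]
So \eqref{eq:hyp} holds with $q=2$, $K=d+1$ and $A=C\delta$. We take this constant large enough that $|g|\le R$. We also have
\begin{equation}\label{eq:uJ}
\sum_j\Delta_j=u_J,\qquad |u_J-g|\le C\eps,\qquad \max_js_j\le\delta(\log n)^C .
\end{equation}

\subsubsection*{The estimator}
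For each $x$ we choose a trigonometric polynomial $\Psi_x$ that approximates $t\mapsto|\tilde f(x)+t|^r$ on $[-R,R]$. Write $F(x):=|f(x)|+\eps$.

If $|\tilde f(x)|>4R$, this function has Lipschitz constant at most $C|f(x)|^{r-1}$, and we use \eqref{eq:jack}.

If $|\tilde f(x)|\le4R$, we multiply the function by $\psi(t/R)$ and extend it with period $4R$. Here $\psi$ is a fixed smooth function that equals one on $[-1,1]$ and has support in $(-2,2)$. Jackson's theorem applies with $s=r$ and $H\le C$. It gives an error of at most $C\eps^r$ and an oscillation of at most $C\delta^r$.

In both cases,
\[
\sup_{|t|\le R}\big|\Psi_x(t)-|\tilde f(x)+t|^r\big|\le C\eps F(x)^{r-1},\qquad
\osc\Psi_x\le CL^r\eps F(x)^{r-1}.
\]
Let $T(x)$ be the statistic \eqref{eq:T} built from $\Psi_x$ and the $Z_{jk}(x)$. By \eqref{eq:uJ}, the difference between $|\tilde f(x)+u_J(x)|^r$ and $|f(x)|^r$ is at most $C\eps F(x)^{r-1}$. Lemma \ref{lem:key} now yields
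\begin{equation}\label{eq:ptW}
\begin{split}
\big|\E T(x)-|f(x)|^r\big|&\le C\eps F(x)^{r-1},\\
\Var T(x)&\le e^{2C_0L}(\log n)^C\eps^2F(x)^{2r-2}.
\end{split}
\end{equation}
Put $\widehat I:=\int T(x)\,dx$ and $\widehat N:=\min\{M,(\widehat I_+)^{1/r}\}$.

\subsubsection*{Its error}
Let $N:=\|f\|_r+\eps$, so that $\|F\|_r\le N$. By \eqref{eq:ptW} and Jensen's inequality, the bias of $\widehat I$ for $\|f\|_r^r$ is at most $C\eps N^{r-1}$. The contributions of different cubes are independent, so
\[
\Var\widehat I\le h^d\int\Var T(x)\,dx .
\]

If $r\le2$, then $\int F^{2r-2}\le N^{2r-2}$. If $r>2$, then \eqref{eq:taylor} and the equivalence of norms on polynomials give $\|f\|_\infty\le C(\delta+h^{-d/r}\|f\|_r)$. Since $\delta=L\eps$, this implies $\|F\|_\infty\le Ch^{-d/r}N$. Hence
\[
\int F^{2r-2}\le\|F\|_\infty^{r-2}N^r\le Ch^{-d(1-2/r)}N^{2r-2}.
\]
With $\bar r:=\max(r,2)$, both cases give
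\[
(\Var\widehat I)^{1/2}\le e^{C_0L}(\log n)^Ch^{d/\bar r}\,\eps N^{r-1}.
\]
Choose $\kappa$ so that $e^{C_0L}\le h^{-d/(2\bar r)}$. Then $\E|\widehat I-\|f\|_r^r|\le C\eps N^{r-1}$.

For $y,y'\ge0$ we have
\[
|y-y'|\le\eps+\frac{|y^r-y'^r|}{\max(y',\eps)^{r-1}},
\]
because $|y^r-y'^r|\ge|y-y'|\max(y,y')^{r-1}$. Taking $y=(\widehat I_+)^{1/r}$ and $y'=\|f\|_r$ gives $\E|\widehat N-\|f\|_r|\le C\eps$. The event excluded at the start adds at most $M/n$. \qed

\subsection{Proof of Proposition \ref{prop:upper}}
We may assume $\Phi_i(0)=0$. The targets then lie in $[-M,M]$, and we truncate the final estimates to this interval. Events of probability $O(1/n)$ can therefore be ignored. We describe the estimator for one response and drop the index $i$.

Set
\[
K:=d+D+1,\quad \kappa:=\tfrac12(\tfrac12-b),\quad q:=\max(2,2\vartheta/\kappa),\quad L:=\lfloor\kappa C_0^{-1}\log n\rfloor,
\]
where $C_0$ comes from Lemma \ref{lem:key}. Define $J$ and $m_j$ by \eqref{eq:par}.

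A Poisson variable of mean $n/2$ exceeds $n$ with probability at most $e^{-cn}$. We may therefore work with four independent Poisson samples, numbered I to IV, each of mean size $n_*:=n/8$.

We use the Poisson form of Rosenthal's inequality. If $(\omega_i)$ is a Poisson process with intensity measure $\mu$, then
\begin{equation}\label{eq:ros}
\Big\|\sum_i\phi(\omega_i)-\int\phi\,d\mu\Big\|_q\le C_q\big(\|\phi\|_{L^2(\mu)}+\|\phi\|_{L^q(\mu)}\big).
\end{equation}

\subsubsection*{Sample I: a pilot fit}
Let $N_Q$ be the number of points of sample I in $Q$. With sums over these points, put
\[
G_Q:=\mathrm{Id}+\sum v(X_l)v(X_l)^\top,\qquad \widehat\lambda_Q:=G_Q^{-1}\sum Y_lv(X_l),
\]
and let $\tilde f:=\widehat\lambda_Q^\top v$ on $Q$. Then
\[
G_Q^{1/2}(\widehat\lambda_Q-\lambda_Q)=G_Q^{-1/2}\Big(-\lambda_Q+\sum e(X_l)v(X_l)+\sum(Y_l-f(X_l))v(X_l)\Big).
\]
The matrix with columns $G_Q^{-1/2}v(X_l)$ has operator norm at most one. The first two terms therefore have norm at most $C+C\delta\sqrt{N_Q}$. Given the covariates, Hoeffding's inequality shows that each coordinate of the third term exceeds $t$ in absolute value with probability at most $2e^{-2t^2}$.

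A union bound over cubes, coordinates and responses gives an event $\Omega_1$, of probability $1-O(1/n)$, on which
\[
|G_Q^{1/2}(\widehat\lambda_Q-\lambda_Q)|\le C\omega_Q,\qquad \omega_Q:=\delta\sqrt{N_Q}+\sqrt{\log n}.
\]
For $x\in Q$ define $w(x):=\omega_QG_Q^{-1/2}v(x)$. On $\Omega_1$, the residual $g:=f-\tilde f$ satisfies, within each cube,
\begin{equation}\label{eq:gR}
\begin{split}
|g(x)|&\le C(\delta+|w(x)|),\\
|g(x)-g(x')|&\le C\big(\delta|z-z'|^\gamma+|w(x)-w(x')|\big).
\end{split}
\end{equation}

Since $v^\top G_Q^{-1}v\le D$, the Sherman--Morrison formula gives
\[
v^\top G_Q^{-1}v\le(1+D)\,v^\top(G_Q+vv^\top)^{-1}v .
\]
Adding a point to the sample increases $\omega_Q$. The Mecke formula for Poisson processes therefore gives
\[
\E\int_Q|w|^2dP\le\frac{1+D}{n_*}\,\E\Big[\omega_Q^2\sum_{X_l\in Q}v(X_l)^\top G_Q^{-1}v(X_l)\Big]\le\frac{(1+D)D}{n_*}\,\E\omega_Q^2 .
\]
Sum over $Q$ and use \eqref{eq:bal} to obtain $\E\int|w|^2dP\le C\delta^2$. Let $a(x)$ be the smallest of the numbers $\delta,2\delta,4\delta,\dots$ that is at least $|w(x)|$. Then
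\begin{equation}\label{eq:a}
\E\|a\|_{L^2(P)}^2\le C\delta^2 .
\end{equation}

\subsubsection*{Nested partitions}
Put two points in the same cell of $\cB_j$ if all of the following hold: they lie in the same cube $Q$; they have the same value of $a$; and their vectors $(z,w/a)$ lie in the same half-open dyadic cube of side $2^{-j}$ in $\mathbb R^{d+D}$. These partitions are nested and depend only on the covariates. Each pair of a cube $Q$ and a value of $a$ contributes at most $C2^{j(d+D)}$ cells to $\cB_j$.

Let $B_j(x)$ be the cell of $\cB_j$ that contains $x$. By \eqref{eq:gR}, on $\Omega_1$,
\begin{equation}\label{eq:osc}
|g(x')|\le Ca(x),\qquad |g(x)-g(x')|\le Ca(x)2^{-\gamma j}\qquad(x'\in B_j(x)).
\end{equation}
Among the cells of $\cB_0,\dots,\cB_J$ on which $a\le1$, at most $(\log n)^C$ lie in any one cube $Q$.

\subsubsection*{Sample II: cell probabilities}
Let $\widehat p(B)$ be the number of points of sample II in $B$, divided by $n_*$. Put $p_n:=(\log n)^{4+1/\gamma}/n$. Bernstein's inequality gives an event $\Omega_2$, of probability $1-O(1/n)$, on which
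\[
|\widehat p(B)-P(B)|\le\frac{\max(P(B),p_n)}{4L}
\]
for all cells with $a\le1$. For such a cell, $\widehat p(B)\ge p_n$ implies $|P(B)/\widehat p(B)-1|\le1/L$, while $\widehat p(B)<p_n$ implies $P(B)\le2p_n$.

Define
\[
\cG:=\{x:\ a(x)\le1,\ \widehat p(B_J(x))\ge p_n\}.
\]
On $\Omega_2$, Markov's inequality and the count of cells give
\begin{equation}\label{eq:bad}
P(\cG^c)\le\|a\|_{L^2(P)}^2+2p_nh^{-d}(\log n)^C\le\|a\|_{L^2(P)}^2+\delta^2(\log n)^C .
\end{equation}
From now on we condition on samples I and II and assume that $\Omega_1\cap\Omega_2$ holds.

\subsubsection*{Sample III: the multiscale statistic}
Split sample III into independent Poisson blocks indexed by $(j,k)$, for $j\le J$ and $k\le m_j$, of mean sizes $n_j:=n_*2^{-j}/(14L)$. For a cell $B$ put
\[
S_{jk}(B):=\frac{1}{n_j\widehat p(B)}\sum_{l\in\text{block }(j,k)}(Y_l-\tilde f(X_l))\mathbf 1_{\{X_l\in B\}} .
\]
For $x\in\cG$ let $Z_{jk}(x):=S_{jk}(B_j(x))-S_{jk}(B_{j-1}(x))$, omitting the second term when $j=0$. Its mean is $\Delta_j=u_j-u_{j-1}$, where $u_{-1}:=0$ and
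\[
u_j(x):=\frac1{\widehat p(B_j(x))}\int_{B_j(x)}g\,dP .
\]
By \eqref{eq:osc}, and because $1/L\le2\cdot2^{-\gamma j}$ for $j\le J$,
\begin{equation}\label{eq:uR}
|u_j(x)-g(x)|\le Ca(x)2^{-\gamma j},\qquad |\Delta_j(x)|\le Ca(x)2^{-\gamma j}.
\end{equation}

The summands in $Z_{jk}(x)$ are bounded by a constant, by \eqref{eq:osc} and $a(x)\le1$. The choice of $p_n$ ensures $n_jP(B_j(x))\ge1$. Thus \eqref{eq:ros} gives
\[
\|Z_{jk}(x)-\Delta_j(x)\|_q\le s_j(x):=C\big(n_j\widehat p(B_j(x))\big)^{-1/2}.
\]
Therefore \eqref{eq:hyp} holds with
\[
A(x):=Ca(x)+\sum_{j=0}^J2^{-Kj}s_j(x).
\]
This amplitude can be computed from the data, is the same for all responses, and is bounded by a constant on $\cG$.

Let $T(x)$ be the statistic \eqref{eq:T} for the approximant \eqref{eq:jack} of $t\mapsto\Phi(\tilde f(x)+t)$. Put $T(x):=0$ outside $\cG$. Lemma \ref{lem:key} and \eqref{eq:uR} give, for $x\in\cG$,
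\begin{equation}\label{eq:ptR}
|\E T(x)-\Phi(f(x))|\le\frac{CA(x)}{L},\qquad
\|T(x)-\E T(x)\|_q\le\frac{n^\kappa(\log n)^C}{\sqrt{nP(B_J(x))}} .
\end{equation}

\subsubsection*{Integrated bias}
Apply the Cauchy--Schwarz inequality separately for each value $a=2^l\delta$. Since $P(a=2^l\delta)^{1/2}\le\|a\|_{L^2(P)}/(2^l\delta)$, we get
\[
\sum_{B\in\cB_j}\sqrt{P(B)}\le C\big(h^{-d}2^{j(d+D)}\big)^{1/2}\,\frac{\|a\|_{L^2(P)}}{\delta}.
\]
Using \eqref{eq:bal} and $L\le\log n$, it follows that
\[
\int_\cG s_j\,dP\le Cn_j^{-1/2}\sum_{B\in\cB_j}\sqrt{P(B)}\le C2^{Kj/2}\|a\|_{L^2(P)}.
\]
Hence $\int_\cG A\,dP\le C\|a\|_{L^2(P)}$. By \eqref{eq:bad} and \eqref{eq:ptR}, simultaneously for all responses,
\begin{equation}\label{eq:biasR}
\Big|\E\int T\,dP-\int\Phi(f)\,dP\Big|\le\frac{C\|a\|_{L^2(P)}}{L}+M\|a\|_{L^2(P)}^2+\delta^2(\log n)^C .
\end{equation}
By \eqref{eq:a}, the expectation of the right side over sample I is at most $C\eps_n$.

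\subsubsection*{Integrated fluctuation and sample IV}
The variables $U_Q:=\int_QT\,dP$ are independent. Each cube contains at most $(\log n)^C$ cells of $\cB_J$ that lie in $\cG$. By \eqref{eq:ptR} and the inequalities of Minkowski and Cauchy--Schwarz,
\[
\|U_Q-\E U_Q\|_q\le n^{\kappa-1/2}(\log n)^C\sqrt{P(Q)} .
\]
The Marcinkiewicz--Zygmund inequality then gives
\[
\Big\|\sum_Q(U_Q-\E U_Q)\Big\|_q\le C\Big(\sum_Q\|U_Q-\E U_Q\|_q^2\Big)^{1/2}\le n^{\kappa-1/2}(\log n)^C .
\]

Our estimator is $\widehat I:=n_*^{-1}\sum_lT(X_l)$, where the sum is over sample IV. By \eqref{eq:ptR}, $\|T(x)\|_q\le n^\kappa(\log n)^C$ for every $x$. Apply \eqref{eq:ros} conditionally on sample III and then average over that sample. This gives
\[
\Big\|\widehat I-\int T\,dP\Big\|_q\le n^{\kappa-1/2}(\log n)^C .
\]
The expected maximum of $n^\vartheta$ variables is at most $n^{\vartheta/q}\le n^{\kappa/2}$ times their largest $L^q$ norm. The two fluctuation terms therefore contribute at most
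\[
n^{3\kappa/2-1/2}(\log n)^C=n^{-b-\kappa/2}(\log n)^C=o(\eps_n).
\]
Together with \eqref{eq:biasR}, this proves the proposition. \qed

\subsection{Proof of Theorem \ref{thm:dro}}

\subsubsection*{Upper bounds}
For $U$ with values in $[0,1]$, put $\pi_U(\eta):=\E(U-\eta)_+$. For $s\in[0,1]$,
\[
\int_s^1F_U^{-1}(t)\,dt=\min_{\eta\in[0,1]}\{(1-s)\eta+\pi_U(\eta)\}.
\]
Each $\zeta\in\cZ$ is, almost everywhere, an integral of the indicators $\mathbf 1_{[s,1)}$ against a positive measure of mass at most $\Lambda$. Therefore
\begin{equation}\label{eq:stop}
|\rho(U)-\rho(U')|\le\Lambda\sup_{\eta\in[0,1]}|\pi_U(\eta)-\pi_{U'}(\eta)| .
\end{equation}

Take a $(1/n)$-net of $\Theta$ with at most $Cn^{d_\Theta}$ points, and the grid $\eta\in\{0,1/n,\dots,1\}$. Apply Proposition \ref{prop:upper} to the responses $\ell(\theta,X,Y)$ and the functions $\Phi(t)=(t-\eta)_+$. This estimates all the numbers $\pi_{f_\theta(X)}(\eta)$ with a maximal error $\mathcal E$ such that $\E\mathcal E\le C\eps_n$.

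For each $\theta$ in the net, choose a law $\widehat U_\theta$ on the grid that minimizes the maximal discrepancy between $\pi_{\widehat U_\theta}$ and these estimates. Rounding $f_\theta(X)$ to the grid shows that the minimum is at most $\mathcal E+1/n$. All the functions $\pi_U$ are $1$-Lipschitz, so \eqref{eq:stop} gives
\[
|\rho(\widehat U_\theta)-V(\theta)|\le2\Lambda(\mathcal E+1/n).
\]
Let $\widehat V(\theta):=\rho(\widehat U_\theta)$ on the net, and extend it to $\Theta$ by the nearest net point. Let $\widehat\theta$ minimize $\widehat V$ on the net. The function $V$ is Lipschitz in $\theta$, so (b) follows. Taking $\Theta$ to be a single point gives the upper bound in (a).

\subsubsection*{Lower bounds}
The functional $\rho$ is positively homogeneous and satisfies $|\rho(U)-\rho(U')|\le\Lambda\|U-U'\|_1$. Its deviation $\rho(U)-\E U$ is zero for $U=0$. For $U$ uniform on $[-1,1]$, the deviation is at least $\int_0^1(2s-1)\zeta(s)\,ds$, which is positive for a nonconstant nondecreasing $\zeta$. Thus Assumption \ref{ass} holds with $p=1$. Since $\frac12+f\in\cH$ on the support of the priors and $\rho(\frac12+f(X))=\frac12+\rho(f(X))$, Proposition \ref{prop:lower} gives the lower bound in (a).

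For (c), use the same priors. Let $Y^0\equiv\frac12+\tau_n$ and $Y^1\mid X\sim\mathrm{Bernoulli}(\frac12+f(X))$. All conditional costs belong to $\cH$, and
\[
V(\theta)=\tfrac12+\tau_n+\theta\big(\rho(f(X))-\tau_n\big).
\]
By Proposition \ref{prop:lower}(i), outside events of vanishing probability, the regret is at least $c\eps_n(1-\widehat\theta)$ under $\Pi_0$ and at least $c\eps_n\widehat\theta$ under $\Pi_1$. By (ii), the expectations of $\widehat\theta\in[0,1]$ under the two priors differ by $o(1)$. The two Bayes regrets therefore sum to at least $c\eps_n(1-o(1))$. \qed

\end{document}
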